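\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defin}{Definition}[section]
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\HH}{\mathbb H}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\eps}{\varepsilon}

\title[Resonances for hyperbolic manifolds with cusps]
{Fractal Weyl bounds and optimal bounds on the number of resonances
for hyperbolic manifolds with cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the fractal Weyl upper bound for the resonances of every
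non-elementary geometrically finite hyperbolic manifold of infinite volume,
with cusps of any rank. We obtain the optimal bound in discs under a weak
arithmetic condition on the cusps, and show that without such a condition
the number of resonances can grow arbitrarily fast.
\end{abstract}

\maketitle

Three features of a geometrically finite hyperbolic manifold govern the
number of its resonances: its dimension, the dimension of its limit set, and
the angles through which its cusps are twisted. We prove one estimate which
accounts for all three. In a strip the angles play no role, and the estimate
is the fractal Weyl upper bound. In a large disc they do matter, and a family
of examples shows that the estimate describes their effect correctly. To
obtain it we compare the poles of the resolvent with those of a sum over an
orbit in the sphere at infinity.

\section{Introduction}

Let $X=G\backslash\HH^{n+1}$, $n\geq1$, where $G$ is a discrete,
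torsion-free, non-elementary, geometrically finite group of isometries. We
assume that $X$ has infinite volume. Write $\Lambda$ for the limit set,
$\Omega\neq\emptyset$ for its complement in the sphere at infinity, and
$\delta$ for the Hausdorff dimension of $\Lambda$.

Guillarmou and Mazzeo \cite{GM} proved that the resolvent
$R(s)=(\Delta_X-s(n-s))^{-1}$ continues from $\Re s>n$ to $\CC$ as a
meromorphic family of operators $C_c^\infty(X)\to C^\infty(X)$, with polar
coefficients of finite rank. Its poles are the resonances. The multiplicity
$\mult(s_1)$ is the dimension of the sum of the ranges of the polar
coefficients at $s_1$; for $s_1\neq n/2$ this is the rank of the residue.
Resonances are always counted with multiplicity.

\begin{thm}\label{thm:strip}
For every $K>0$ there is a constant $C_K$ such that, for all $T\in\RR$, the
region $\{\Re s\geq-K,\ |\Im s-T|\leq1\}$ contains at most
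$C_K(1+|T|)^{\delta}$ resonances.
\end{thm}

Bounds of this type originate with Sj\"ostrand \cite{Sj}; see \cite{Z2} for a
survey. When $X$ has no cusps they were proved by Zworski \cite{Z1} for
surfaces, by Guillop\'e, Lin and Zworski \cite{GLZ} for Schottky groups, and
by Datchev and Dyatlov \cite{DD} in general. A cusp makes the trapped set
noncompact, and to our knowledge the problem has then been open even for
surfaces. The closest result is that of Naud, Pohl and Soares \cite{NPS}, who
obtained the bound with a logarithmic loss for finite covers of Hecke triangle
surfaces. For general $X$, Borthwick and Guillarmou \cite{BG} proved a
polynomial bound in strips whose exponent does not involve $\delta$. We do not
address the matching lower bound, which is the fractal Weyl conjecture.

To count in large discs we need some data from the cusps. Place a cusp of rank
$k$ at infinity. A subgroup of finite index in its stabilizer, which we fix,
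acts on $\RR^{n-k}_y\times\RR^k_z$ by
\begin{equation}\label{eq:h}
h_\ell(y,z)=(A_\ell y,z+\ell),\qquad \ell\in L.
\end{equation}
Here $L\subset\RR^k$ is a lattice and the $A_\ell$ are commuting orthogonal
maps. In complex coordinates which diagonalize them, each monomial satisfies
$(A_\ell y)^\beta=e^{i\ell\cdot\vartheta_\beta}y^\beta$ for some
$\vartheta_\beta\in\RR^k$. With
$L^*=\{\xi:\xi\cdot L\subset2\pi\mathbb Z\}$, put
\[
b_\beta=\min\{|\xi|:\ \xi\in L^*-\vartheta_\beta,\ \xi\neq0\},\qquad
\mathcal A(u)=\sum_{\text{cusps}}\ \sum_{|\beta|\leq u}\log^+\frac1{b_\beta}.
\]
Let $\mathcal N(T,K)$ be the number of resonances with $|s-iT|\leq K$.

\begin{thm}\label{thm:main}
There is a constant $C$ such that, for all $K\geq1$ and $T\in\RR$,
\[
\mathcal N(T,K)\leq CK^{n+1}\Big(1+\frac{|T|}K\Big)^{\delta}
+CK\mathcal A(CK).
\]
\end{thm}

Since there are no resonances with $\Re s>n$, fixing $K$ gives Theorem
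\ref{thm:strip}. Taking $T=0$ gives the following.

\begin{cor}\label{cor:disc}
Suppose that at each cusp $b_\beta\geq\exp(-C(1+|\beta|)^k)$, where $k$ is the
rank. Then $\mathcal N(0,K)=\mathcal O(K^{n+1})$.
\end{cor}

The hypothesis holds whenever the $A_\ell$ have finite order, and so for every
hyperbolic three-manifold. The bound was known for surfaces \cite{GZ1}, where
it is attained \cite{GZ3}, and for manifolds without cusps
\cite{PP,CV,Bor}. With cusps of lower rank, the best bound we know of is
$\mathcal O(K^{n+1}(\log K)^{n+2})$. It was proved in \cite{BG} under a
Diophantine condition, namely a polynomial lower bound on $b_\beta$. Without
that condition the estimate of \cite{BG} can grow faster than any power of
$K$, and it has not been clear whether the counting function can do so. Our
last theorem shows that it can. Let $\|\cdot\|$ denote the distance to
$\mathbb Z$.

\begin{thm}\label{thm:ex}
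For $\vartheta$ irrational, let
$S(u)=\sum_{1\leq m\leq u}\log(1/\|m\vartheta\|)$. There is a geometrically
finite hyperbolic four-manifold $X_\vartheta$, with three cusps of rank one,
for which
\[
c\big(K^4+K^2S(K/4)\big)\leq\mathcal N(0,K)\leq C\big(K^4+K^2S(CK)\big)
\]
when $K$ is large. In particular, given any function $F$, there is a
$\vartheta$ such that $\mathcal N(0,K_j)>F(K_j)$ along a sequence
$K_j\to\infty$.
\end{thm}

The plan of the proof comes from Christiansen's work \cite{Ch} on manifolds
with cylindrical ends. There one builds a separate determinant for each region
in which resonances are to be counted, and applies Jensen's formula at a base
point which moves with the region and at which there is a uniform lower bound.
The large part of the operator has finite rank, and it is estimated one mode
of the cross-section at a time. For us the base point is $N+iT$, with $N$
comparable to $K$, and the modes are the functions $y^\beta e^{i\xi\cdot z}$
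in the cusps.

We apply this plan to a transfer operator on the sphere at infinity, and here
we borrow several other ideas. Orbit sums are used to study resonances in
\cite{PP,BO}. Transfer operators with cutoffs on $C^N$, split by Taylor's
formula, appear in \cite{Ru}. Working at distance $1/|T|$ from the limit set
is the idea of \cite{GLZ}, and letting $N$ grow with the radius, with suitably
chosen cutoffs, is that of \cite{GZ2,BG}. Subtracting a Taylor polynomial at a
parabolic point goes back to Mayer \cite{Ma}. The step which handles cusps
without loss is to refine the Taylor approximation slowly as one approaches a
parabolic point. The inequality $\delta>k/2$ makes the cost of this summable.

\section{Preliminaries}

The constants $C,c>0$ never depend on $K$, $T$ or $s$. A constant written
$C_d$ depends only on the dimension $d$. All of them may change from line to
line.

We use the upper half-space model, with points $q=(t,x)$, and arrange that
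$\infty\in\Omega$. Then $\Lambda$ is a compact subset of $\RR^n$. The group
$G$ acts by M\"obius maps on $\RR^d\cup\{\infty\}$ both for $d=n$ and for
$d=n+1$, with the same limit set. We write $|g'|$ for the linear distortion of
a M\"obius map. If $g\infty\neq\infty$, then
\begin{equation}\label{eq:mob}
g(x)=g(\infty)+c\,O\frac{x-x_g}{|x-x_g|^2},\qquad |g'(x)|=\frac c{|x-x_g|^2},
\end{equation}
with $O$ orthogonal and $x_g=g^{-1}\infty$. Moreover
$|gx-gx'|^2=|g'(x)||g'(x')||x-x'|^2$.

We use the following standard facts. The first three are in \cite{Bow}, and
the last is in \cite{Su1,Su2,DOP}.
\begin{itemize}
\item[(F1)] Each $\zeta\in\Lambda$ is either conical, and then
$\sup_{\gamma\in G}|\gamma'(\zeta)|=\infty$, or parabolic. The parabolic
points form finitely many orbits, one for each cusp.
\item[(F2)] For a parabolic point $p$ there is a M\"obius map $\iota$ with
$\iota(\infty)=p$ such that $g_\ell=\iota h_\ell\iota^{-1}\in G$, with
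$h_\ell$ the maps \eqref{eq:h} of the corresponding cusp. Write
$w=(y,z)=\iota^{-1}x$; if $d=n+1$, the height is one of the $y$ variables.
Then $|y|$ is bounded on $\Lambda\setminus\{p\}$, and on $GB$ for every
compact $B\subset\RR^d\setminus\Lambda$.
\item[(F3)] There is a $G$-invariant, locally finite family of disjoint open
horoballs, based at the parabolic points, such that $G$ acts cocompactly on
the part of the convex hull $\mathcal C$ of $\Lambda$ outside them.
\item[(F4)] For $o\in\HH^{n+1}$ we have
$\#\{\gamma:\dist(o,\gamma o)\leq\tau\}\leq Ce^{\delta\tau}$. Also
$\delta>k/2$ for the rank $k$ of each cusp.
\end{itemize}

The box dimension of $\Lambda$ is $\delta$ \cite{SU}. We need this without any
loss.

\begin{lemma}\label{l:cover}
For $0<\rho\leq1$, the set $\Lambda$ is covered by $C\rho^{-\delta}$ balls of
radius $\rho$.
\end{lemma}
\begin{proof}
Fix $o\in\mathcal C$ outside the horoballs. For $\zeta\in\Lambda$, let
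$\zeta_\tau$ be the point at distance $\tau$ from $o$ on the ray to $\zeta$.
If $\dist(\zeta_\tau,\zeta'_\tau)\leq2$, then $|\zeta-\zeta'|\leq Ce^{-\tau}$.
So it suffices to cover the points $\zeta_\tau$ by $Ce^{\delta\tau}$
hyperbolic unit balls.

The last point of $[o,\zeta_\tau]$ outside the horoballs is within distance
$C$ of some $\gamma o$. Put $u=\tau-\dist(o,\gamma o)\geq-C$. Then
$\gamma^{-1}\zeta_\tau\in\mathcal C$ is within $u+C$ of $o$. It is either
within $C$ of $o$ or in one of finitely many horoballs. In the coordinates of
(F2) for such a horoball, it satisfies
\[
t\geq c,\qquad |y|\leq C,\qquad t^2+|z|^2\leq Cte^u.
\]
The part of this set with $2^i\leq t\leq2^{i+1}$ is covered by
$C(e^u2^{-i})^{k/2}$ unit balls, so the whole set is covered by $Ce^{ku/2}$.
Summing over $\gamma$ and using (F4) gives $Ce^{\delta\tau}$.
\end{proof}

Fix an integer $N\geq1$ and $r>0$. For $f\in C^N(\RR^d)$ put
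\[
|f|_{x,\rho}=\sum_{|\alpha|\leq N}\frac{|\partial^\alpha f(x)|}{\alpha!}
\rho^{|\alpha|},\qquad \|f\|=\sup_x|f|_{x,r},
\]
and let $\mathcal B$ be the Banach space of $f\in C^N$ with $\|f\|<\infty$.
The Taylor polynomial of degree $N-1$ at $a$ is
\[
J_af=\sum_{|\alpha|<N}v_{a,\alpha}(f)\Big(\frac{x-a}r\Big)^\alpha,
\]
and the functionals $v_{a,\alpha}$ have norm at most one.

\begin{lemma}\label{l:norms}
\textup{(i)} $|f_1f_2|_{x,\rho}\leq|f_1|_{x,\rho}|f_2|_{x,\rho}$.

\textup{(ii)} If $f$ is holomorphic and bounded by $M$ on the polydisc of
radius $2\rho$ about $x$, then $|f|_{x,\rho}\leq2^dM$.

\textup{(iii)} If $g$ is a holomorphic map on that polydisc, real at real
points, and $|g-g(x)|\leq M$ there, then
$|f\circ g|_{x,\rho}\leq|f|_{g(x),2^dM}$.

\textup{(iv)} $|f-J_af|_{x,\rho}\leq C_d^N\big((\rho+|x-a|)/r\big)^N\|f\|$.
\end{lemma}
\begin{proof}
Parts (i)--(iii) follow from Cauchy's estimates, by multiplying and composing
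majorant series. For (iv), use $|\partial^\sigma f|\leq\sigma!\,r^{-N}\|f\|$
for $|\sigma|=N$. By Taylor's formula the left side is at most
\[
r^{-N}\|f\|\sum_{|\sigma|=N}\ \sum_{\alpha+\beta=\sigma}
\frac{\sigma!}{\alpha!\beta!}\rho^{|\alpha|}|x-a|^{|\beta|}
\leq(N+1)^d\Big(\frac{\rho+|x-a|}r\Big)^N\|f\|. \qedhere
\]
\end{proof}

All our cutoffs are made by convolving a characteristic function with $2N$
mollifiers of width $\lambda/2N$, as in \cite[Section 1.4]{Ho}. We call the
result a cutoff of width $\lambda$. It takes values in $[0,1]$ and satisfies
$|\partial^\alpha\chi|\leq(C_dN/\lambda)^{|\alpha|}$ for $|\alpha|\leq2N$.
Hence
\begin{equation}\label{eq:cut}
|\chi|_{x,\rho}\leq e^{C_dN\rho/\lambda},\qquad
|1-\chi|_{x,\rho}\leq e^{C_dN\rho/\lambda}.
\end{equation}
From cutoffs $\chi_1,\chi_2,\dots$ we form partitions of unity by taking
$\chi_i\prod_{j<i}(1-\chi_j)$.

\section{Orbit Sums and Poles of the Resolvent}

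\subsection{Multiplicities}

\begin{defin}
Let $A(s)$ be linear maps from a vector space $\mathcal X$ to a Banach space,
such that $A(s)f$ is meromorphic near $s_1$ for each $f\in\mathcal X$. We
denote by $\mu_{s_1}(A)$ the dimension of the space of principal parts at
$s_1$ of the functions $A(s)f(s)$, where $f(s)$ runs over the polynomials with
coefficients in $\mathcal X$.
\end{defin}

For a simple pole this is the rank of the residue. For matrices it is the
maximal multiplicity of \cite{Ch}.

\begin{lemma}\label{l:mult}
If $A_1$ is a meromorphic family of bounded operators, then
$\mu_{s_1}(A_1A_2)\leq\mu_{s_1}(A_1)+\mu_{s_1}(A_2)$. If $A$ is a meromorphic
square matrix with $\det A\not\equiv0$, then
$\ord_{s_1}\det A=\mu_{s_1}(A^{-1})-\mu_{s_1}(A)$.
\end{lemma}
\begin{proof}
The polynomials $f$ for which $A_2f$ is holomorphic form a subspace of
codimension $\mu_{s_1}(A_2)$. For these $f$, replacing $A_2f$ by a Taylor
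polynomial of high degree does not change the principal part of $A_1A_2f$.
This proves the inequality, and shows that holomorphic invertible factors do
not change $\mu_{s_1}$. Such factors reduce $A$ to a diagonal matrix with
entries $(s-s_1)^{j}$ \cite[Lemma 3.1]{Ch}, for which the identity is clear.
\end{proof}

\subsection{Relation between the Resolvent and Orbit Sums}

Let $d\in\{n,n+1\}$, and let $B\subset\RR^d$ be compact and disjoint from
$\Lambda$ and $G\infty$. Then $GB$ is bounded. For $\Re s>d$ define
\[
\Phi(s)f(x)=\sum_{\gamma\in G}|\gamma'(x)|^sf(\gamma x),\qquad x\in B.
\]
The next proposition is proved in Section \ref{s:main}.

\begin{prop}\label{p:phi}
Let $K\geq1$ and $T\in\RR$. For suitable $N$ and $r$, the family
$\Phi(s):\mathcal B\to C(B)$ continues meromorphically to an open disc which
meets $\{\Re s>d\}$ and contains $\{|s-iT|\leq K\}$. If $d=n$, then
\[
\sum_{|s_1-iT|\leq K}\mu_{s_1}(\Phi)\leq
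CK^{n+1}(1+|T|/K)^\delta+CK\mathcal A(CK).
\]
\end{prop}

The kernel $R(s;q,q')$, lifted to $\HH^{n+1}$, is symmetric. By elliptic
regularity it is meromorphic in $s$ when $q\notin Gq'$. Its polar coefficients
$A_j(q,q')$ at $s_1$ are annihilated by a power of $\Delta-s_1(n-s_1)$, so
they are real analytic in $q$. Let $\mathcal R_{s_1}$ be the span of the
functions $A_j(\cdot,q')$. Its dimension is $\mult(s_1)$.

For $\Re s>n$ we have $R(s;q,q')=\sum_\gamma R_0(s;q,\gamma q')$. With
$Q=t^2+t'^2+|x-x'|^2$, the kernel on $\HH^{n+1}$ is \cite{GZ2}
\begin{equation}\label{eq:R0}
R_0(s;q,q')=\frac{(tt')^s}{2\pi^{n/2}}\sum_{j\geq0}
\frac{\Gamma(s+2j)}{j!\,\Gamma(s-\frac n2+j+1)}\frac{(tt')^{2j}}{Q^{s+2j}}.
\end{equation}

For the rest of this section take $d=n$ and let $B$ be a closed ball. Put
$P(q',x)=t'/(t'^2+|x-x'|^2)$. The Eisenstein series is
\begin{equation}\label{eq:E}
E(s;x,q')=\sum_\gamma P(\gamma q',x)^s
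=\Phi(s)\big[\chi_\infty P(q',\cdot)^s\big](x),\qquad x\in B,
\end{equation}
where $\chi_\infty\in C_c^\infty(\RR^n)$ equals one on $GB$. By Proposition
\ref{p:phi} it is meromorphic on $\CC$, with values in smooth functions of
$q'$.

\begin{lemma}\label{l:bdry}
For each $q'$, the function $t^{-s}R(s;(t,x),q')$ is meromorphic in $s\in\CC$
with values in the holomorphic functions on a complex neighborhood of
$\{0\}\times B$. Its Taylor series in $t$ is
\begin{equation}\label{eq:taylor}
\frac1{2\pi^{n/2}}\sum_{j\geq0}
\frac{(-t^2\partial_x^2/4)^j}{j!\,\Gamma(s-\frac n2+j+1)}\,\Gamma(s)E(s;x,q'),
\qquad \partial_x^2=\sum_i\partial_{x_i}^2.
\end{equation}
\end{lemma}
\begin{proof}
Let $\tilde\Phi(s)$ be the orbit sum in dimension $n+1$ at the single point
$q'$. The closure of $Gq'$ is a compact subset of $\RR^{n+1}$ disjoint from
$\{0\}\times B$. Choose $\chi\in C_c^\infty(\RR^{n+1})$ equal to one on it and
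vanishing near $\{0\}\times B$. By \eqref{eq:R0},
\[
f_{s,q}(q'')=\chi(q'')(tt'')^{-s}R_0(s;q,q'')
\]
extends to a smooth function of $q''\in\RR^{n+1}$. It is meromorphic in $s$,
even in $t$, and holomorphic in $q$ on a complex neighborhood of
$\{0\}\times B$ which does not depend on $s$. The height of $\gamma q'$ is
$|\gamma'(q')|t'$. Therefore
\[
t^{-s}R(s;q,q')=t'^s\,\tilde\Phi(s)f_{s,q}
\]
for large $\Re s$. Proposition \ref{p:phi} with $d=n+1$ gives the first
statement.

Write the Taylor series as $\sum t^{2j}u_j(s,x)$. For large $\Re s$,
\eqref{eq:R0} shows that $u_0$ is the first term of \eqref{eq:taylor}. The
equation $(\Delta-s(n-s))R=0$ gives
$4j(s-\frac n2+j)u_j=-\partial_x^2u_{j-1}$. This proves \eqref{eq:taylor} for
large $\Re s$, and hence for all $s$.
\end{proof}

\begin{thm}\label{thm:link}
We have $\mult(s_1)\leq\mu_{s_1}(\Phi)$ unless $s_1=-j$ with
$j\in\{0,1,2,\dots\}$. In that case
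$\mult(s_1)\leq\mu_{s_1}(\Phi)+C(1+j)^n$.
\end{thm}
\begin{proof}
Let $\mathcal X$ be the span of the point masses in $\HH^{n+1}$, and let
$f(s)$ be a polynomial with coefficients in $\mathcal X$. As $f$ varies, the
residues of $R(s)f(s)$ at $s_1$ fill out $\mathcal R_{s_1}$.

Suppose $\Gamma(s)E(s)f(s)$ is holomorphic at $s_1$. Since $1/\Gamma$ is
entire, so are all the coefficients in \eqref{eq:taylor}, applied to $f(s)$.
Thus the principal part of $R(s)f(s)$ vanishes on an open set, and by
analyticity it vanishes identically. It follows that
$\mult(s_1)\leq\mu_{s_1}(\Gamma E)$.

By \eqref{eq:E}, $\Gamma(s)E(s)$ is the product of $\Phi(s)$ and the map
$q'\mapsto\Gamma(s)\chi_\infty P(q',\cdot)^s$. This map is holomorphic except
for simple poles at $s=-j$. Its residue there takes values in $\chi_\infty$
times the polynomials of degree at most $2j$. Now apply Lemma \ref{l:mult}.
\end{proof}

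\section{Proof of Theorem \ref{thm:main}}\label{s:main}

We must show that
\[
\mathcal N(T,K)\leq CK^{n+1}(1+|T|/K)^\delta+CK\mathcal A(CK).
\]
The extra terms in Theorem \ref{thm:link} contribute at most $CK^{n+1}$. So it
remains to prove Proposition \ref{p:phi}. We shall write
$\Phi(s)=\Psi(s)(I-\mathcal L_s)^{-1}$, where $\Psi$ has few poles and
$\mathcal L_s$ is the sum of a small operator and one of finite rank.

\subsection{The transfer operator}

Let $\eps_0>0$ be a small number, which will depend only on $d$. Fix a closed
ball $B_0$ containing $GB$ and the unit neighborhood of $\Lambda$. To each
$\zeta\in\Lambda$ we attach an open ball $B_\zeta$ centered at $\zeta$ and some
elements $g\in G$, called branches. Each branch comes with a compact set $Y_g$
and a number $\lambda_g\geq1$.

If $\zeta$ is conical, use (F1) to choose $g$ and $B_\zeta$ so that
$\eps_0^{-1}<|(g^{-1})'|<\infty$ on $\overline{B_\zeta}$. This $g$ is the only
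branch, with $Y_g=g^{-1}\overline{B_\zeta}$ and $\lambda_g=1$.

If $\zeta=p$ is parabolic, use the coordinates of (F2). Let
$\psi_p(w)=\psi_1(y)\psi_0(z)$, where $\psi_0,\psi_1$ are cutoffs of width one,
$\sum_\ell\psi_0(z+\ell)=1$, and $\psi_1=1$ on a ball about $0$ containing the
$y$ coordinates of $GB$. Then $\psi_p$ is supported in a compact set $W_p$
independent of $N$, and
\begin{equation}\label{eq:psi}
\sum_{\ell\in L}\psi_p\circ\iota^{-1}\circ g_\ell^{-1}=1\quad\text{on }GB.
\end{equation}
The compact set $Y_p=B_0\cap\iota(W_p)$ does not contain $p$. For $x$ near
$Y_p$ and large $\ell$, \eqref{eq:mob} gives
\begin{equation}\label{eq:par}
|g_\ell'(x)|\asymp|\ell|^{-2},\qquad |g_\ell x-p|\asymp|\ell|^{-1}.
\end{equation}
Choose $L_0\geq2$ so that \eqref{eq:par} holds and
$|g_\ell'|\leq\eps_0/|\ell|$ near $Y_p$ for $|\ell|\geq L_0$. Then choose $B_p$
disjoint from $g_\ell(Y_p)$ for all $|\ell|<L_0$. The branches are the
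$g=g_\ell$ with $|\ell|\geq L_0$, and we put $Y_g=Y_p$, $\lambda_g=|\ell|$.

Select a finite set $\mathcal Z\subset\Lambda$ whose balls cover $\Lambda$, and
keep only the branches attached to it. The poles of the $g_\ell$ tend to $p$.
Hence there is $c_0>0$ such that, for every branch and every $x$ within $c_0$
of $Y_g$,
\begin{equation}\label{eq:branch}
|x-x_g|\geq c_0,\qquad
c_0\lambda_g^{-2}\leq|g'(x)|\leq\eps_0\lambda_g^{-1}.
\end{equation}

Now we bring in $K$ and $T$. Put
\[
N=\lceil C_1K\rceil,\qquad r=\frac{\eps_1N}{N+|T|},\qquad s_0=N+iT,\qquad
\DD=\{|s-s_0|<N+2K\}.
\]
The constant $\eps_1$ is small and $C_1$ is large. Both are chosen after the
cover, and neither depends on $K$ or $T$. On $\DD$ we have
\[
-2K<\Re s<3N,\qquad |s|r\leq3\eps_1N.
\]

Using cutoffs of fixed width, choose $\chi_\zeta\in C_c^\infty(B_\zeta)$,
$\zeta\in\mathcal Z$, with sum one near $\Lambda$. By listing first some
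cutoffs with small disjoint supports, we arrange that $\chi_p=1$ on a fixed
neighborhood of each parabolic $p\in\mathcal Z$. Let
$\varphi_g=\chi_\zeta\circ g$ for a conical branch, and
$\varphi_g=(\psi_p\circ\iota^{-1})(\chi_p\circ g)$ for a parabolic one. On $B_0$
define
\[
\tilde{\mathcal L}_sf=\sum_g\varphi_g\,|g'|^s\,f\circ g .
\]
By \eqref{eq:mob}, \eqref{eq:cut}, \eqref{eq:branch} and Lemma \ref{l:norms},
if $\eps_1$ is small then for $s\in\DD$ and $x\in Y_g$
\begin{equation}\label{eq:one}
\big|\varphi_g|g'|^sf\circ g\big|_{x,r}\leq
C_d^N|g'(x)|^{\Re s}\,|f|_{gx,\,C_d|g'(x)|r}.
\end{equation}

Next we localize near $\Lambda$. Let $\{x_\nu\}$ be a maximal $r$-separated
subset of $\Lambda$. From cutoffs of width $r/2$ which equal one on
$B(x_\nu,2r)$, form a partition $\eta_\nu\in C_c^\infty(B(x_\nu,4r))$. At most
$C_d$ of these supports meet at any point, so $\|\eta_\nu\|\leq C_d^N$. The sum
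$\eta=\sum\eta_\nu$ equals one near $\Lambda$. Set
$\mathcal L_s=\eta\tilde{\mathcal L}_s$.

For $\Re s>d$ the sum defining $\Phi(s)f$ is unchanged when $f$ is replaced by
$|g'|^sf\circ g$, $g\in G$. Together with \eqref{eq:psi} this gives
$\Phi(s)\tilde{\mathcal L}_sf=\Phi(s)(\sum\chi_\zeta f)$. Therefore
\begin{equation}\label{eq:id}
\begin{gathered}
\Phi(s)(I-\mathcal L_s)=\Psi(s),\\
\Psi(s)f=\Phi(s)\Big[\Big(1-\sum\chi_\zeta\Big)f
+(1-\eta)\tilde{\mathcal L}_sf\Big].
\end{gathered}
\end{equation}
The function in brackets vanishes near $\Lambda$, so only finitely many
$\gamma\in G$ contribute to $\Psi(s)$.

At the base point, \eqref{eq:branch} and \eqref{eq:one} give
\begin{equation}\label{eq:base}
\|\mathcal L_{s_0}\|\leq C_d^N\sum_g(\eps_0/\lambda_g)^N
\leq C(C_d\eps_0)^N\leq\tfrac12,
\end{equation}
provided $\eps_0$ is small in terms of $d$ and $C_1$ is large.

\subsection{The part of finite rank}

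By (F4) we can fix $\kappa\in(0,\frac12)$ with $(2-\kappa)\min(\delta,k)>k$ for
the rank $k$ of every cusp. Put $\rho_g=\eps_0r\lambda_g^{-\kappa}$. To each
pair $(\nu,g)$ with $\eta_\nu\varphi_g\not\equiv0$ we assign a point
$a=a(\nu,g)$ such that
\[
|g(x_\nu)-a|\leq\rho_g .
\]
Let $L_1=C_2r^{-2}$ with $C_2$ large. If $\lambda_g\geq L_1$, then by
\eqref{eq:par} we may, and do, take $a=p$. For these branches
$\chi_p\circ g=1$ near $Y_p$. The other pairs are divided into levels: a pair
has level $j$ if $2^j\leq\lambda_g<2^{j+1}$. There are at most $C\log(1/r)$
levels.

\begin{lemma}\label{l:net}
The points $a(\nu,g)$ can be chosen so that the pairs of level $j$ use at most
$C(1+2^{-cj}r^{-\delta})$ of them.
\end{lemma}
\begin{proof}
Level $0$ consists of the conical branches. Since $g(x_\nu)\in\Lambda$, this
case follows from Lemma \ref{l:cover}. For $j\geq1$ fix $p$, of rank $k$. We
must cover the points $g_\ell(x_\nu)$, $|\ell|\asymp2^j$, by balls of radius
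$cr2^{-\kappa j}$. Let $\rho=r2^{(2-\kappa)j}$.

Suppose $\rho\leq1$. There are at most $C2^{jk}$ branches, and each has
Lipschitz constant $C2^{-2j}$ near $Y_p$. By Lemma \ref{l:cover},
$C2^{jk}\rho^{-\delta}$ balls suffice.

Suppose $\rho\geq1$. In the $w$ coordinates the points lie in
$\{|y|\leq C,\ |z|\leq C2^j\}$, and $\iota$ has Lipschitz constant $C2^{-2j}$
on the set of these points. So $C(1+2^{jk}\rho^{-k})$ balls suffice, and
$\rho^{-k}\leq\rho^{-\min(\delta,k)}$.

In both cases the claim follows from the choice of $\kappa$.
\end{proof}

Write $\mathcal L_s=\mathcal S_s+\mathcal F_s$, where
\[
\mathcal S_sf=\sum_{(\nu,g)}\eta_\nu\varphi_g|g'|^s\,(f-J_af)\circ g,\qquad
\mathcal F_sf=\sum_{(\nu,g)}\eta_\nu\varphi_g|g'|^s\,(J_af)\circ g .
\]
For $x\in\supp\eta_\nu$, \eqref{eq:branch} gives
\begin{equation}\label{eq:near}
|gx-a|+C_d|g'(x)|r\leq C_d\rho_g .
\end{equation}
By \eqref{eq:one} and Lemma \ref{l:norms}(iv), the series for $\mathcal S_s$
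converges uniformly on $\DD$, and
\begin{equation}\label{eq:small}
\|\mathcal S_s\|\leq(C_d\eps_0)^Nc_0^{-2K}\sum_g\lambda_g^{4K-\kappa N}
\leq\tfrac12 .
\end{equation}
Here we fix $\eps_0$ so that $C_d\eps_0\leq\frac12$ in \eqref{eq:base},
\eqref{eq:near} and \eqref{eq:small}, and then take $C_1$ large.

The only infinite sums in $\mathcal F_s$ come from the branches with
$\lambda_g\geq L_1$. For a parabolic $p\in\mathcal Z$ they contribute
\begin{equation}\label{eq:tail}
\eta\,(\psi_p\circ\iota^{-1})\,|(\iota^{-1})'|^s\sum_{|\alpha|<N}
r^{-|\alpha|}v_{p,\alpha}(f)\,Z_\alpha(s,\iota^{-1}x),
\end{equation}
where
\[
Z_\alpha(s,w)=\sum_{|\ell|\geq L_1}F(h_\ell w),\qquad
F(w)=|\iota'(w)|^s(\iota(w)-p)^\alpha .
\]
Let $\mathcal P=\{j/2:\ j\in\mathbb Z,\ j\leq d\}$, and let $I_p$ be the set of
pairs $(\beta,\xi)$ with $|\beta|<N$, $\xi\in L^*-\vartheta_\beta$ and
$|\xi|\leq N$. Note that $\#I_p\leq CN^d$.

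\begin{lemma}\label{l:zeta}
For $w\in W_p$, the function $Z_\alpha$ continues meromorphically to $\DD$, and
\[
Z_\alpha(s,w)=Z_\alpha^0(s,w)
+\sum_{(\beta,\xi)\in I_p}c_{\alpha\beta\xi}(s)\,y^\beta e^{i\xi\cdot z}.
\]
Here $Z^0_\alpha$ is holomorphic in $s$, with
$|Z_\alpha^0|_{w,1}\leq r^{-CN}$. If $\xi\neq0$, then $c_{\alpha\beta\xi}$ is
holomorphic and bounded by $r^{-CN}(N/|\xi|)^{2N}$. The function
$c_{\alpha\beta0}$ has at most simple poles, in $\mathcal P$, and is bounded by
$r^{-CN}(1+\dist(s,\mathcal P)^{-1})$.
\end{lemma}
\begin{proof}
Since $r\leq\eps_1$, factors $e^{CN}$ may be absorbed in $r^{-CN}$. Translating
$z$, we may assume that the pole of $\iota$ is $(y_0,0)$. By \eqref{eq:mob},
$F(y,u)$ is homogeneous of degree $-2s-|\alpha|$ in $(y-y_0,u)$. For real
$u\neq0$ it is holomorphic on
$\{|\tilde y-y_0|+|\tilde u-u|\leq r|u|\}$. Because $|s|r\leq N$, it is bounded
there by $e^{CN}|u|^{-2\Re s-|\alpha|}$.

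Expand $F$ in powers of $y-y_0$ up to degree $N-1$. For bounded complex $y$,
and $\tilde u$ within bounded distance of a real $u$ with $|u|\geq L_1/2$, the
remainder is at most $e^{CN}|u|^{4K}(r|u|)^{-N}$. Its sum over
$|\ell|\geq L_1$ converges on $\DD$. By Lemma \ref{l:norms}(ii) we may include
this sum in $Z^0_\alpha$.

Write the powers of $y-y_0$ in terms of the monomials $y^\beta$. What is left
is a linear combination, with coefficients of total size $e^{CN}$, of sums
\begin{equation}\label{eq:lat}
y^\beta\sum_{|\ell|\geq L_1}e^{i\ell\cdot\vartheta_\beta}H(z+\ell),
\qquad |\beta|<N.
\end{equation}
Here $H$ is a Taylor coefficient of $F$. It is holomorphic in $s$ and
homogeneous of degree $-2s-m$ in $u$, for an integer $0\leq m<2N$. For
$|u|\geq1$ it is bounded by $r^{-CN}|u|^{4K}$ on
$\{|\tilde u-u|\leq r|u|/2\}$.

Let $\chi$ be a cutoff of fixed width which vanishes for $|u|\leq1$ and equals
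one for $|u|\geq2$. By Cauchy's estimates,
\begin{equation}\label{eq:der}
|\partial^\sigma(\chi H)(u)|\leq r^{-CN}N^{|\sigma|}|u|^{4K-|\sigma|},
\qquad|\sigma|\leq2N.
\end{equation}
In \eqref{eq:lat} replace $H$ by $\chi H$ and add the terms with $|\ell|<L_1$.
By \eqref{eq:der} and $L_1=C_2r^{-2}$, the added terms may be included in
$Z^0_\alpha$. For $\Re s>d$, Poisson's formula shows that the completed sum is
a constant times
\[
y^\beta\sum_{\xi\in L^*-\vartheta_\beta}\widehat{\chi H}(\xi)\,e^{i\xi\cdot z}.
\]

If $\xi\neq0$, integrate by parts $2N$ times. By \eqref{eq:der},
$\widehat{\chi H}(\xi)$ is holomorphic on $\DD$ and bounded by
$r^{-CN}(N/|\xi|)^{2N}$. For $|\xi|>N$ we have
$|e^{i\xi\cdot z}|_{w,1}\leq e^{CN}(|\xi|/N)^N$. So the sum over these $\xi$
converges and may be included in $Z_\alpha^0$. Finally, by homogeneity,
\[
\widehat{\chi H}(0)=\int_{|u|\leq2}\chi H\,du
+\frac{2^{k-2s-m}}{2s+m-k}\int_{|u|=1}H . \qedhere
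\]
\end{proof}

We can now write $\mathcal F_s=U(s)V$, where $V:\mathcal B\to\CC^M$ lists all
the functionals $v_{a,\alpha}$ in use. The family $U(s)$ is holomorphic on
$\DD$ except for simple poles in $\mathcal P$. Its residues involve only the
$v_{p,\alpha}$, so they have rank at most $CN^d$.

The same is true of $\Psi(s)$. Indeed, it involves only the values of $f$ and
$\tilde{\mathcal L}_sf$ on finitely many sets $\gamma B\subset B_0$. In the
terms with $|\ell|\geq L_1$, the contribution of $f-J_pf$ is dominated by a
multiple of $\sum|\ell|^{4K-N}$, and that of $J_pf$ is continued by Lemma
\ref{l:zeta}. Thus
\begin{equation}\label{eq:poles}
\mu_{s_1}(U)+\mu_{s_1}(\Psi)\leq
\begin{cases}CN^d,&s_1\in\mathcal P,\\0,&s_1\notin\mathcal P.\end{cases}
\end{equation}

\subsection{The determinant}

Put $\mathcal E=N^{d+1}r^{-\delta}+N\mathcal A(N)$. When $d=n+1$, it is
understood that $\mathcal A$ is defined with the additional $y$ variable.

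\begin{lemma}\label{l:det}
Let $s\in\DD$ with $\dist(s,\mathcal P)\geq e^{-N}$, and let $W$ be an operator
on $\mathcal B$ with $\|W\|\leq2$. Then
$\log|\det(I+W\mathcal F_s)|\leq C\mathcal E$.
\end{lemma}
\begin{proof}
Give $\CC^{M_i}$ the supremum norm. Suppose that $\mathcal F_s=\sum_iU_iV_i$,
where $V_i:\mathcal B\to\CC^{M_i}$ has norm at most one, and that the numbers
$\Theta_i\geq1$ satisfy $\sum\|U_i\|/\Theta_i\leq1$. Our determinant is that of
the block matrix $(\delta_{ii'}+V_iWU_{i'})$. Divide the columns in block $i'$
by $\Theta_{i'}$. Each row then has $\ell^1$ norm at most $3$, and so
\begin{equation}\label{eq:had}
\log|\det(I+W\mathcal F_s)|\leq\sum_iM_i\log(3\Theta_i).
\end{equation}
We use three kinds of block.

First, there is one block for each level $j$, in which $V_i$ lists the
$v_{a,\alpha}$ used at that level. By Lemma \ref{l:net},
$M_i\leq CN^d(1+2^{-cj}r^{-\delta})$. At any point at most $C_d$ of the
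$\eta_\nu$ are nonzero, and there are at most $C2^{jd}$ branches of level $j$.
So \eqref{eq:one} and \eqref{eq:near} give $\|U_i\|\leq e^{CN(1+j)}$. We may
take $\Theta_i$ of the same form. These blocks contribute at most
\[
CN^{d+1}\sum_{j\leq C\log(1/r)}(1+j)(1+2^{-cj}r^{-\delta})
\leq CN^{d+1}r^{-\delta}.
\]

Second, there is one block for each parabolic $p\in\mathcal Z$, formed by the
terms $Z_\alpha^0$ in \eqref{eq:tail}. Here $M_i\leq N^d$, and we may take
$\Theta_i=r^{-CN}$.

Third, each $(\beta,\xi)\in I_p$ gives a block with $M_i=1$. Its range is
spanned by
\[
\eta\,(\psi_p\circ\iota^{-1})\,|(\iota^{-1})'|^s\,y^\beta e^{i\xi\cdot z},
\]
a function of norm at most $e^{CN}$. By Lemma \ref{l:zeta} we may take
$\Theta_i=r^{-CN}(N/|\xi|)^{2N}$ if $\xi\neq0$, and $\Theta_i=r^{-CN}$ if
$\xi=0$. A translate of $L^*$ has at most one point in a small fixed ball about
the origin. Comparing the sum over its other points with an integral, we get
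\[
\sum_{\xi\in L^*-\vartheta_\beta,\ 0<|\xi|\leq N}\log\frac N{|\xi|}
\leq CN^k+\log^+\frac1{b_\beta}.
\]
There are at most $N^{d-k}$ values of $\beta$. So the blocks of the second and
third kinds contribute at most $CN^{d+1}\log(1/r)+CN\mathcal A(N)$ to
\eqref{eq:had}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:phi}]
Let $W_s=(I-\mathcal S_s)^{-1}$. By \eqref{eq:small} it is holomorphic on
$\DD$, with norm at most $2$. Put
\[
\mathbf M(s)=I-VW_sU(s),\qquad
D(s)=\det\mathbf M(s)=\det(I-W_s\mathcal F_s).
\]
By \eqref{eq:base}, $I-W_{s_0}\mathcal F_{s_0}$ is invertible, with inverse
$I+(I-\mathcal L_{s_0})^{-1}\mathcal F_{s_0}$. Lemma \ref{l:det}, applied to
this inverse, gives the lower bound at the base point:
\begin{equation}\label{eq:lower}
\log|D(s_0)|\geq-C\mathcal E .
\end{equation}
In particular $D\not\equiv0$. Hence \eqref{eq:id} continues $\Phi$ to $\DD$ by
the formula
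\[
\Phi=\Psi\,(I-\mathcal L_s)^{-1}
=\Psi\,\big(W_s+W_sU\mathbf M^{-1}VW_s\big).
\]
By Lemma \ref{l:mult}, $\mu_{s_1}(\mathbf M)\leq\mu_{s_1}(U)$ and
\begin{equation}\label{eq:count}
\mu_{s_1}(\Phi)\leq\ord_{s_1}D+\mu_{s_1}(\Psi)+2\mu_{s_1}(U).
\end{equation}

The disc $\DD$ contains at most $CK$ points of $\mathcal P$. By
\eqref{eq:poles}, the total order of the poles of $D$ is therefore at most
$CN^{d+1}$. These poles are at distance at least $N/2$ from $s_0$. Choose
$\varrho\in(N+\frac32K,N+2K)$ so that the circle $|s-s_0|=\varrho$ stays at
distance $e^{-N}$ from $\mathcal P$. On this circle
$\log|D|\leq C\mathcal E$, by Lemma \ref{l:det}. Since
$\varrho/(N+K)\geq1+c$, Jensen's formula and \eqref{eq:lower} show that $D$ has
at most $C\mathcal E$ zeros in $|s-s_0|\leq N+K$.

This last disc contains $\{|s-iT|\leq K\}$. Sum \eqref{eq:count} over it, using
\eqref{eq:poles}, and recall that $N\asymp K$ and $r^{-1}\asymp1+|T|/K$.
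\end{proof}

\section{Proof of Theorem \ref{thm:ex}}

We have to construct $X_\vartheta$ and prove that
\[
c\big(K^4+K^2S(K/4)\big)\leq\mathcal N(0,K)\leq C\big(K^4+K^2S(CK)\big).
\]
The last assertion of the theorem then follows by choosing $\vartheta$ with
$\log(1/\|m_j\vartheta\|)>j|F(4m_j)|$ for a sequence $m_j\to\infty$.

Let $G_0$ be the free group generated by
$\gamma_1=\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and
$\gamma_2=\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$. The
surface $G_0\backslash\HH^2$ has finite area and three cusps, whose stabilizers
are generated by $\gamma_1$, $\gamma_2$ and $\gamma_1\gamma_2^{-1}$. Define a
character by $\chi(\gamma_1)=e^{2\pi i\vartheta}$ and
$\chi(\gamma_2)=e^{-2\pi i\vartheta}$.

In the hyperboloid model, write the points of $\HH^4$ as
$q=(\sqrt{1+|y|^2}\,\mathbf u,y)$, with $\mathbf u\in\HH^2$ and $y\in\CC$. Let
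$\gamma\in G_0$ act by $(\mathbf u,y)\mapsto(\gamma\mathbf u,\chi(\gamma)y)$,
and let $X_\vartheta$ be the quotient. The convex hull of the limit set is
$\HH^2$, so $X_\vartheta$ is geometrically finite. Its cusps have rank one and
rotation angles $2\pi\vartheta$, $-2\pi\vartheta$ and $4\pi\vartheta$. Hence
$\mathcal A(u)\leq Cu^2+CuS(2u)$, and Theorem \ref{thm:main} gives the upper
bound.

For $m\geq1$, consider the Laplacian on functions on $\HH^2$ satisfying
$\phi(\gamma\mathbf u)=\chi(\gamma)^{-m}\phi(\mathbf u)$. Since $\chi^m$ is
nontrivial at every cusp, the spectrum is discrete \cite{He}. Let $\phi_i$ be
an orthonormal basis of eigenfunctions. Write the eigenvalues as
$\sigma_i(1-\sigma_i)$, with $\Re\sigma_i\geq\frac12$ and $\Im\sigma_i\geq0$.

\begin{lemma}\label{l:res}
The multiplicity of $s_1$ as a resonance of $X_\vartheta$ is at least the
number of triples $(m,i,j)$, with $m\geq1$ and $j\geq0$, for which
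$s_1=\sigma_i-m-2j$.
\end{lemma}
\begin{proof}
A point $x\in\Omega$ corresponds to a null vector $(\mathbf v,e^{i\omega})$,
with $\mathbf v\in\HH^2$, and
\[
P(q,x)=c(x)\Big(\sqrt{1+|y|^2}\cosh\dist(\mathbf u,\mathbf v)
-\Re(ye^{-i\omega})\Big)^{-1},\qquad c(x)>0.
\]
Let $e(s;x,q)=\Gamma(s)E(s;x,q)/\Gamma(s-\frac12)$ for $x\in B$. By Lemma
\ref{l:bdry}, this is a constant times the limit of $t^{-s}R(s;(t,x),q)$ as
$t\to0$. So its polar coefficients at $s_1$, as functions of $q$, lie in the
finite-dimensional space $\mathcal R_{s_1}$.

Apply the holomorphic derivative $\partial_y^m$ at $y=0$. For large $\Re s$,
\[
\partial_y^me\big|_{y=0}=
\frac{c(x)^se^{-im\omega}\,\Gamma(s+m)}{2^m\,\Gamma(s-\frac12)}
\sum_{\gamma\in G_0}
\frac{\chi(\gamma)^m}{(\cosh\dist(\gamma\mathbf u,\mathbf v))^{s+m}} .
\]
The operator on $\HH^2$ with kernel $(\cosh\dist)^{-a}$ acts on an
eigenfunction with parameter $\sigma$ as multiplication by
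\[
\frac{2^{a-1}\sqrt\pi}{\Gamma(a)}\,
\Gamma\Big(\frac{a-\sigma}2\Big)\Gamma\Big(\frac{a+\sigma-1}2\Big),
\]
as one sees by applying it to $t^\sigma$ in the upper half-plane. Thus
$\partial_y^me|_{y=0}$ equals
\[
\frac{\sqrt\pi\,2^{s-1}c(x)^se^{-im\omega}}{\Gamma(s-\frac12)}\sum_i
\Gamma\Big(\frac{s+m-\sigma_i}2\Big)\Gamma\Big(\frac{s+m+\sigma_i-1}2\Big)
\phi_i(\mathbf u)\overline{\phi_i(\mathbf v)} .
\]
The gamma factors decay exponentially in $|\sigma_i|$, and
$\sum_{|\sigma_i|\leq\tau}|\phi_i|^2$ is locally $\mathcal O(\tau^2)$. So this
series gives the meromorphic continuation.

The $i$th term has a pole at each point $\sigma_i-m-2j$. If
$\sigma_i\neq\frac12$, this is because $1/\Gamma(s-\frac12)$ does not vanish
there. If $\sigma_i=\frac12$, it has a simple zero and the product of the gamma
factors has a double pole. As $x$ runs over $B$, the point $\mathbf v$ covers
an open set, on which the $\phi_i$ are linearly independent. Hence the image of
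$\mathcal R_{s_1}$ under $\partial_y^m|_{y=0}$ contains every $\phi_i$ with
$s_1\in\{\sigma_i-m-2j:j\geq0\}$.

Rotations in $y$ are isometries of $X_\vartheta$, so $\mathcal R_{s_1}$ is the
direct sum of its weight spaces for them. The map $\partial_y^m|_{y=0}$
vanishes on all but the space of weight $m$. The contributions of different $m$
therefore add.
\end{proof}

It remains to count eigenvalues. We claim that for large $\tau$, uniformly in
$m$,
\begin{equation}\label{eq:eig}
\#\{i:\ \sigma_i(1-\sigma_i)\leq\tau^2\}\geq
c\tau^2+c\tau\log\frac1{\|m\vartheta\|}.
\end{equation}
By the min-max principle, test functions supported in a fixed embedded disc
give at least $c\tau^2$ eigenvalues.

For the second term we use the familiar accumulation of eigenvalues in a cusp
at which a character is nearly trivial. Choose $b\equiv-m\vartheta$ modulo $1$
with $|b|=\|m\vartheta\|$. In the cusp
$\{x+it:\ t>1,\ 0\leq x\leq2\}$ take the functions
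\[
t^{1/2}f(\log t)\,e^{i\pi bx},\qquad f\in H_0^1\big(0,\log(1/|b|)\big).
\]
Since $|b|t\leq1$ on their support, the Rayleigh quotient is at most
$\frac14+\pi^2+\|f'\|_{L^2}^2/\|f\|_{L^2}^2$. This gives at least
$\lfloor(2\pi)^{-1}\tau\log(1/|b|)\rfloor$ eigenvalues below $\tau^2$.
Averaging the two bounds proves \eqref{eq:eig}.

Take $\tau=K/4$, $1\leq m\leq K/4$ and $0\leq j\leq K/8$. For each $i$ counted
in \eqref{eq:eig} we have $|\sigma_i-m-2j|\leq K$. Lemma \ref{l:res} now gives
\[
\mathcal N(0,K)\geq cK\sum_{1\leq m\leq K/4}
\Big(K^2+K\log\frac1{\|m\vartheta\|}\Big)
\geq c\big(K^4+K^2S(K/4)\big),
\]
which completes the proof. \qed

\end{document}
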